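\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{define}{Definition}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cu}{\mathord{\cup}}
\newcommand{\ca}{\mathord{\cap}}

\begin{document}
\pagestyle{plain}
\title{Quiver Hecke Algebras and Colored $\gl(m|n)$ Tangle Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
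\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In [Su], J. Sussan attached to every oriented tangle a functor between derived categories of singular blocks of parabolic category $\mathcal O$, and proved that isotopic tangles give isomorphic functors. These functors lift the Reshetikhin--Turaev invariant of the vector representation of $\mathfrak{sl}_k$. A Koszul dual construction is given in [MS]. B. Webster extended the theorem to all finite dimensional irreducible representations of all simple Lie algebras [We]. S. Cautis gave a second treatment of arbitrary labels in type A [Ca], and the type A link homologies were identified with one another in [MW].

These results do not cover Lie superalgebras. For $\gl(1|1)$ there are constructions from Floer theory [EPV], [ALR] and a knot homology built from foams [RW]. A. Sartori categorified tensor powers of the vector representation of $\gl(1|1)$ by subquotients of $\mathcal O$ [Sa], and J. Grant categorified the skew Howe action for $\gl(m|n)$ [Gr]. Neither has dual representations, so neither has cups and caps. For the vector representation there are also the $\gl(m|n)$ link homologies of [OR] and the HOMFLYPT homology of oriented tangles of [BC].

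Here we extend Sussan's theorem to $\gl(m|n)$ for all $m$ and $n$, allowing every irreducible polynomial representation $V_\lambda$ as a label. Our categories are subcategories of the derived category of an ordinary quiver Hecke algebra. The strands of a tangle sit on the edges of a quiver of type $A_\infty$, upward strands to the right and downward strands to the left. The two sides are separated by $n$ further edges, and $m$ red vertices are attached to the quiver. Crossings and cups are given by multiplying with explicit modules and localizing. Caps are adjoint to cups.

Several ideas are borrowed. The construction lifts the mixed skew Howe duality of H. Queffelec and A. Sartori [QS]. Red vertices and their standard modules come from [We], and the use of lowering operators alone comes from [Tu]. Proposition \ref{KK} is modeled on the exact sequence of Kang and Kashiwara [KK]; see also [NV]. Sorting the strands by orientation, with an exchange move as the key relation, is the method of W. Ballinger and L. Conners [BC]. Projectors are obtained from infinite twists, as in [Rz] and [Ca].

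Section 2 fixes conventions and lists five relations among tangles. Section 3 constructs the categories, and section 4 proves the five relations for functors. Section 5 deduces the main results for exterior powers. Section 6 treats arbitrary partitions.

Fix $m,n\geq0$, not both zero, and any field $\Bbbk$. The boundary of a tangle whose components are labeled by partitions is a sequence $\varepsilon$ of partitions with signs.

\begin{thmA}
There are graded triangulated categories $\C(\varepsilon)$ over $\Bbbk$, and an exact functor $\F(T)\colon\C(\varepsilon)\to\C(\varepsilon')$ for every framed oriented tangle $T\colon\varepsilon\to\varepsilon'$ labeled by partitions, such that isotopic tangles give isomorphic functors and $\F(T\circ T')\cong\F(T)\circ\F(T')$. If all labels are columns, then $\F(T)$ has finite cohomological amplitude, and a shift of it is independent of the framing.
\end{thmA}

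The objects of $\C(\varepsilon)$ have graded characters with coefficients in $\mathbb Z((q))$. By the Grothendieck group $[\C(\varepsilon)]$ we mean the $\mathbb Q((q))$-span of these characters.

\begin{thmB}
The group $[\C(\varepsilon)]$ is the tensor product of the $U_q(\gl(m|n))$-modules $V_\lambda$ and $V_\lambda^*$ prescribed by $\varepsilon$. The map $[\F(T)]$ is the Reshetikhin--Turaev operator of $T$, for the ribbon structure whose twist on the vector representation is $(-1)^nq^{m-n}$.
\end{thmB}

The invariant categorified in [Su] is the case $(m,n)=(k,0)$ with all labels a single box. For a link we obtain a bigraded homology which is finite dimensional in each $q$-degree. For $n>0$ its total dimension is infinite already for the unknot. We do not construct cobordism maps. We also do not prove that for $n=0$ our functors are equivalent to those of [Su] or [MS].

\section{Representation Theory of $\gl(m|n)$}

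\subsection{Basic Definitions}\label{basic}
Let $V$ have basis $v_1,\dots,v_{n+m}$, where the indices $c\leq n$ are odd and the others are even. The braiding $R$ acts on $v_c\otimes v_c$ by $q$ if $c$ is even and by $-q^{-1}$ if $c$ is odd. For $c<d$,
$$R(v_c\otimes v_d)=\epsilon_{cd}\,v_d\otimes v_c+(q-q^{-1})v_c\otimes v_d,\qquad R(v_d\otimes v_c)=\epsilon_{cd}\,v_c\otimes v_d .$$
The usual choice is $\epsilon_{cd}=(-1)^{|c||d|}$. One changes $\epsilon_{cd}$ by multiplying each basis tensor by $-1$ for every pair of factors in which the index $c$ precedes the index $d$. This does not affect cups and caps, so we may take all $\epsilon_{cd}=-1$.

The exterior power $\Lambda^aV\subset V^{\otimes a}$ is the common $(-q^{-1})$-eigenspace of the braidings. For a sequence ${\bf a}=(a_1,\dots,a_k)$ put
$$d({\bf a})=\sum_{i<j}\min(a_i,a_j),\qquad \kappa({\bf a})=\sum_i a_i^2-2d({\bf a}).$$
The number $\kappa$ strictly increases when two entries are moved further apart with their sum fixed.

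Let $\lambda$ have columns $a_1,\dots,a_k$. By Schur--Weyl duality [Mi], $\bigotimes_i\Lambda^{a_i}V$ is the sum of one copy of $V_\lambda$ and of modules $V_\mu$ whose column sequence $\bf b$ strictly dominates $\bf a$. Here $V_\lambda=0$ unless $\lambda$ fits in the $(m,n)$-hook. By the content formula for the full twist in the Hecke algebra,
\begin{equation}\label{eigen}
q^{2d({\bf a})}(\text{full twist of the $k$ strands})^{-1}\ \text{ acts on $V_\mu$ by }\ q^{\kappa({\bf b})-\kappa({\bf a})}.
\end{equation}

\subsection{Graphical Calculus}\label{graph}
Consider unframed tangles labeled by positive integers. Call a boundary \emph{sorted} if its downward strands lie to the left of its upward strands, and number each family from the center outwards. Let $\sigma_i$ and $\tau_i$ be the positive crossings of the upward, respectively downward, strands $i$ and $i+1$. Let $\cu$ and $\ca$ be the cup and the cap at the center. With products read from right to left, the following hold for every labeling of the components.
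\begin{enumerate}
\item[(D1)] The $\sigma_i$ are invertible and satisfy the braid relations, as do the $\tau_i$, and $\sigma_i\tau_j=\tau_j\sigma_i$.
\item[(D2)] $\cu\sigma_i=\sigma_{i+1}\cu$ and $\sigma_i\ca=\ca\sigma_{i+1}$, and likewise for $\tau$.
\item[(D3)] $\sigma_1\cu\cu=\tau_1\cu\cu$ and $\ca\ca\sigma_1=\ca\ca\tau_1$.
\item[(D4)] $\ca\sigma_1\tau_1^{-1}\cu=\cu\ca$.
\item[(D5)] $\ca\sigma_1\cu=1=\ca\tau_1^{-1}\cu$.
\end{enumerate}

An arbitrary boundary, placed at $1,2,\dots$, is sorted by the braid that carries each downward point from $p$ to $-p$ along a semicircle in front. Conjugate an elementary tangle by these braids, and suppose that $r$ upward and $s$ downward strands lie to its left. An upward crossing becomes $\sigma_{r+1}^{\pm1}$, and a cup or cap of either orientation becomes
\begin{equation}\label{long}
\cu_{r,s}=\sigma_r\cdots\sigma_1\,\tau_s^{-1}\cdots\tau_1^{-1}\,\cu,\qquad
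\ca_{r,s}=\ca\,\sigma_1^{-1}\cdots\sigma_r^{-1}\,\tau_1\cdots\tau_s .
\end{equation}
So a functor on tangles is determined by its values on $\sigma_i,\tau_i,\cu,\ca$.

\section{Categorification of $\gl(m|n)$ Modules}

\subsection{Quiver Hecke Algebras}
Take the graph with black vertices $i\in\mathbb Z$ and edges $(i,i+1)$. For each even index $c$ and each $i$, add a red vertex $r_{c,i}$ joined to $i$. We use the quiver Hecke algebras [KL], [Ro] of this graph in weights where no red letter is repeated. The dots on red strands are then central, and we set them equal to zero. Let $\D$ be the sum over these weights of the unbounded derived categories of graded modules.

We write $q$ for the upward grading shift, $[1]$ for the cohomological shift, and
$$t=q[1].$$
The quantum factorial is $[a]^!$, and $[a]^!M$ is the corresponding sum of shifts of $M$. A \emph{word of $M$} is a word whose idempotent is nonzero on $M$. The Cartan pairing of the weights of $M$ and $N$ is $(M,N)$. A black letter $j$ also denotes the projective module $\Bbbk[x]$ of weight $\alpha_j$.

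The induction product $M\cdot N$ is exact and left adjoint to restriction. The right adjoint of restriction is $M\boxtimes N\mapsto q^{(M,N)}N\cdot M$ [LV]. The restriction of $M\cdot N$ has a natural Mackey filtration [KL, 2.18]. Its subquotients are obtained by restricting $M$ to $M_1\boxtimes M_2$ and $N$ to $N_1\boxtimes N_2$, and inducing to $q^{-(M_2,N_1)}(M_1\cdot N_1)\boxtimes(M_2\cdot N_2)$. Every statement has a \emph{mirror image}, in which words and products are reversed.

Take an interval of $\mathbb Z$, and choose for each of its edges which endpoint comes first. This gives a \emph{root module}, with a copy of $\Bbbk[x]$ for each ordering of the interval that obeys the choices. All dots act by $x$, and a crossing interchanges two nonadjacent letters and kills two adjacent ones. If there is only one such ordering $w$, we call $w$ a \emph{path} and write $L(w)$. If all the orderings begin with $p$, we call the module a \emph{hook with apex $p$}. For root modules $L,L'$ on adjacent intervals there is an exact sequence
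\begin{equation}\label{glue}
0\to qL'\cdot L\to L\cdot L'\to L''\to0,
\end{equation}
where in $L''$ the endpoint of the new edge that lies in $L$ comes first. Indeed, on each word space $\Bbbk[x,x']$ the first map is $1$ or $\pm(x-x')$. The duality $M^\vee$ on perfect complexes preserves products, and \eqref{glue} gives $L(w)^\vee\cong t^{1-|w|}L(\bar w)$, where $\bar w$ is the reversed path.

We use two known results on finite type A.
\begin{enumerate}
\item[(K1)] [Kat], [BKM]. A convex order assigns to each root a root module $L$, no word of which begins with a larger simple root. One has $L^a\cong[a]^!L^{(a)}$. The \emph{standard modules} are the products of such divided powers in decreasing order. They are perfect and can be ordered to form a full semiorthogonal sequence. Each has as its derived endomorphism algebra a polynomial ring on generators of positive degree, concentrated in cohomological degree $0$.
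\item[(K2)] [BKS]. For adjacent letters $i,j$, the module $L(ij)^{(a)}$ has a projective resolution whose $k$th term is $q^k\,j^{(k)}\cdot i^{(a)}\cdot j^{(a-k)}$, for $0\le k\le a$.
\end{enumerate}
We apply (K1) to convex orders in which the roots not containing a letter $p$ are the largest, and the order on the others refines inclusion. The root modules containing $p$ are then the hooks with apex $p$.

\begin{lemma}\label{char}
Let $M\ne0$ involve only black letters, and let all its words begin with $p$. Then $\wt M$ is a sum of roots containing $p$. If the letter $e$ occurs in $M$, then some word of $M$ begins with an ordering of the interval between $p$ and $e$.
\end{lemma}

\begin{proof}
We may assume that $M$ is simple. Its ungraded character satisfies the Serre relations [KL], so it is a nonzero functional $\chi$ on $U(\mathfrak n^+)$. The $\xi\in\mathfrak n^+$ with $\chi(\xi\,U(\mathfrak n^+))=0$ form a Lie subalgebra $\mathfrak k$, which contains all root vectors not involving $p$. The PBW theorem gives the first claim. If the second failed, $\mathfrak k$ would contain the root vector of the interval. Taking brackets, it would contain all root vectors involving $e$, and PBW would give $\chi=0$.
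\end{proof}

Suppose that either
\begin{enumerate}
\item[(I)] no word of $M$ begins with a letter of $Y$, or
\item[(II)] $Y=L(w)$ and the last letter of $w$ does not occur in $M$.
\end{enumerate}
Then the restrictions of $Y\cdot M$ and $M\cdot Y$ to $(\wt Y,\wt M)$ each have one Mackey term. Adjunction gives a natural map
$$b\colon q^{-(Y,M)}Y\cdot M\to M\cdot Y,$$
whose kernel and cokernel are killed by this restriction. Let $\ad_YM$ be its cone. The map $b$ crosses one block of strands past the other. So in case (I) the map for a product, in either variable, is the composite of the maps for the factors. In particular there is a triangle
\begin{equation}\label{der}
q^{-(Y,M')}(\ad_YM)\cdot M'\to\ad_Y(M\cdot M')\to M\cdot\ad_YM'.
\end{equation}

\begin{lemma}\label{comm}
The map $b$ is an isomorphism in the following cases.
\begin{enumerate}
\item $M$ is a hook, and every letter of $Y$ is a letter of $M$ other than the apex.
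\item Case (II) holds, $M$ has only black letters, and all its words begin with the first letter of $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), by multiplicativity and projective presentations, we may take $Y$ to be a single letter. All words of the kernel and cokernel then begin with the apex, which occurs once. Their weight is not a root, so they vanish by lemma \ref{char}. In (2) they vanish by the second claim of that lemma.
\end{proof}

By the Krull--Schmidt theorem, the resulting commutation rules pass to divided powers.

\begin{lemma}\label{div}
Let $uv$ be a path and $0\le k\le a$. There is a map
$$L(u)^{(a)}\cdot L(v)^{(k)}\to L(uv)^{(k)}\cdot L(u)^{(a-k)}$$
whose cone lies in the thick subcategory generated by the $L(v)\cdot P$ with $P$ finitely generated projective.
\end{lemma}

\begin{proof}
Put $X=L(u)$, $Y=L(v)$ and $X'=L(uv)$. By \eqref{glue}, lemma \ref{comm}(1) and its mirror image, $\ad_YX=X'$, $\ad_YX'=0$ and $X\cdot X'\cong q^{-1}X'\cdot X$. Products of $X$ and $X'$ are right orthogonal to $Y\cdot\D$. By \eqref{der}, the localization that kills $Y\cdot\D$ therefore takes $X^a\cdot Y^k$ to an iterated extension of $[a]^!/[a-k]^!$ copies of $X'^k\cdot X^{a-k}$. The extension splits by (K1). Now pass to summands. The cone of the localization map is compact, so it lies in the thick subcategory.
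\end{proof}

\subsection{The Categories}
The letters $0,\dots,n$ are the \emph{middle} letters. The \emph{outer} letters are $s^+=n+s$ and $s^-=-s$, for $s\geq1$. Put
$$G=L(0,1,\dots,n),\qquad H=L(n,\dots,1,0),\qquad\theta=\wt G .$$
Let $E$, $E_j$ and $E^*$ be the right adjoints of $N\mapsto N\cdot G$, $N\mapsto N\cdot j$ and $N\mapsto H\cdot N$. Thus $E$ restricts to the last $n+1$ letters and applies $\RHom(G,-)$. The functors $E$ and $E^*$ commute because their left adjoints do. By induction from \eqref{glue},
$$EG\cong E^*H\cong\Bbbk[x],\qquad EH\cong E^*G\cong t^{-n}\Bbbk[x].$$
A \emph{fragment} is a string of distinct middle letters that does not contain all of them.

\begin{lemma}\label{leib}
\begin{enumerate}
\item Suppose that no word of $Y$ ends in a fragment containing $0$, or that no word of $N$ ends in a fragment containing $n$. Then there is a natural triangle
$$N\cdot EY\to E(N\cdot Y)\to q^{-(\theta,Y)}EN\cdot Y .$$
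\item Suppose that no word of $Y$ begins with a fragment containing $n$, or that no word of $N$ begins with a fragment containing $0$. Then there is a natural triangle
$$E^*N\cdot Y\to E^*(N\cdot Y)\to q^{-(\theta,N)}N\cdot E^*Y .$$
\end{enumerate}
\end{lemma}

\begin{proof}
In any other Mackey term, the factor of weight $\theta$ is induced from nonzero weights $\beta$ and $\gamma$, coming from $N$ and $Y$. Induction is also right adjoint to restriction, with the order reversed. So $\RHom(L(w),-)$ kills this factor unless $\gamma$ is the weight of an initial segment of $w$. For $G$ this requires $0$ in $\gamma$ and $n$ in $\beta$. For $H$ it requires the opposite.
\end{proof}

The hypotheses on $Y$ hold for all products of outer paths and of increasing paths containing $0,\dots,n$.

Let $\J\subset\D$ be the localizing subcategory generated by $H\cdot\D$ and by $j\cdot\D$ for all outer $j$. It is compactly generated, so the localization $\Pi\colon\D\to\J^\perp$ exists and preserves sums. Put
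$$N*Y=\Pi(N\cdot Y).$$
Since $\J\cdot Y\subset\J$, we have $(N*Y)*Y'\cong N*(Y\cdot Y')$. For the same reason $E$ and $E_j$ preserve $\J^\perp$, where they are right adjoint to $*G$ and $*j$.

For $s\geq1$, call the edge $(n+s-1,n+s)$ \emph{slot} $s$, and the edge $(-s,1-s)$ \emph{slot} $-s$. We now define modules that carry \emph{particles} in slots.

For an odd index $c$, let $X_{c,s}$ be the hook on $[c,n+s-1]$ with apex $n$. Let $X_{c,-s}$ be the hook on $[1-s,c-1]$ with apex $0$. Each carries one particle, in slot $s$ or $-s$.

For an even index $c$, put beads on all edges of $\mathbb Z$ to the left of $i$. The move $j$ takes a bead from $(j-1,j)$ to an empty edge $(j,j+1)$. For a reachable position $B$, let $S_c(B)$ be the simple module, concentrated in degree $0$, with basis the words $r_{c,i}\,j_1\cdots j_k$ whose moves lead to $B$. The level one cyclotomic quotient is semisimple [BK]. So a module with no other red letter, all of whose words begin with $r_{c,i}$, is a sum of shifts of the $S_c(B)$.

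Call $B$ \emph{admissible} if the $n$ edges between $0$ and $n$ are empty. Its particles are the beads in positive slots and the gaps in negative slots. As $i$ varies, the admissible positions correspond bijectively to the finite sets of slots.

\begin{lemma}\label{even}
Let $S=S_c(B)$. Then $\ad_jS=S_c(B')$ if the move $j$ takes $B$ to $B'$, and $\ad_jS=0$ if the move is illegal. The module $S$ is perfect, and $\RHom(S,S)=\Bbbk$. For admissible $B$, the operations $\ad_G$ and $E$ respectively add and remove a pair of particles in the slots $\pm1$, and give zero when this is impossible.
\end{lemma}

\begin{proof}
All words of the kernel and cokernel of $b\colon q^{-(j,S)}j\cdot S\to S\cdot j$ begin with the red letter. So both are sums of shifts of $S_c(B')$, and both vanish if the move is illegal. The kernel is zero because the sum of all dots is injective on $j\cdot S$. The cokernel is a single copy because $\Hom(S\cdot j,S_c(B'))=\Bbbk$. By induction, $S$ is an iterated cone of the projective module of one of its words and of perfect objects $j\cdot K$. This gives the second claim.

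Let $L_k=L(k,\dots,n)$, and suppose that the moves $k+1,\dots,n$ are illegal for $S$. Then $b$ is an isomorphism for $L_{k+1}$ and $S$. Resolve $L_k$ by $qL_{k+1}\cdot k\to k\cdot L_{k+1}$. Naturality and multiplicativity of $b$ give $\ad_{L_k}S\cong\ad_{L_{k+1}}\ad_kS$. For admissible $B$ this applies at each step, so $\ad_GS\cong\ad_n\cdots\ad_0S$. Finally, a word of such an $S$ can end in distinct middle letters only in the order $k,\dots,n$. This computes $ES$, and shows that lemma \ref{leib}(1) applies to $Y=S$.
\end{proof}

\begin{define}
Let $\C\subset\D$ be the localizing subcategory generated by the grading shifts of the products
\begin{equation}\label{gen}
M^+\cdot M^-\cdot S_{n+1}(B_{n+1})\cdots S_{n+m}(B_{n+m}).
\end{equation}
Here the $B_c$ are admissible. The module $M^+$ involves only black letters $\geq1$, and all its nonempty words begin with $n$. The module $M^-$ involves only black letters $\le n-1$, and all its nonempty words begin with $0$. For $n=0$ we take $M^\pm=\Bbbk$.

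The product is \emph{standard} if $M^\pm$ are standard modules. For this we order the hooks on each side first by the distance of the slot from the center, and then by length.
\end{define}

No word of \eqref{gen} begins with an outer letter, and $E^*$ kills \eqref{gen} by lemma \ref{leib}(2). Hence $\C\subset\J^\perp$.

The number $a_s$ of particles in slot $s$ of a standard object $D$ depends only on its weight, and
\begin{equation}\label{wts}
(\theta,D)=a_1+a_{-1}-m,\qquad(\alpha_{s^\pm},D)=a_{\pm(s+1)}-a_{\pm s}.
\end{equation}
Let $\C_{\bf a}$ be the part of $\C$ with occupation numbers ${\bf a}=(a_s)$. It contains finitely many standard objects. Call $N$ \emph{finite} if its total cohomology is finite dimensional in each $q$-degree and vanishes in low $q$-degrees. Let $v(N)$ be the lowest $q$-degree that occurs, and let $\C^f_{\bf a}$ be the category of finite objects.

\begin{prop}\label{sod}
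The standard objects $D$ are compact and can be ordered to form a full semiorthogonal sequence in $\C_{\bf a}$. Each $\RHom(D,D)$ is a polynomial ring as in (K1). Their characters form a basis of $[\C^f_{\bf a}]$. In particular $\C_{\bf a}=0$ if some $a_s<0$.
\end{prop}

\begin{proof}
The module $M^+$ is right orthogonal to each standard module whose first factor does not contain $n$. So are the remaining standard modules, which are the ordered products of hooks. By (K1), $M^+$ lies in the localizing subcategory generated by the latter. The same holds for $M^-$. This proves fullness.

To compute $\RHom(D,D')$, restrict $D'$ to the weights of the $m+2$ factors of $D$. The words of each factor of $D'$ begin with a letter that occurs in no earlier factor of $D$. So the result vanishes unless the weight of each initial partial product of $D$ is at most the corresponding weight for $D'$. If all these weights agree, it is the tensor product of the $\RHom$ spaces of the factors. Now apply (K1) and lemma \ref{even}.

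It follows that a finite object is an iterated cone of objects $D\otimes^L_{\End D}U$ with $U$ finite. By the Koszul resolution, the character of such an object is a multiple of that of $D$. The characters of the $D$ are independent because the Euler form is triangular on them.
\end{proof}

Call an exact functor $\Phi$ \emph{bounded} if it preserves finite objects, acts linearly on characters, and satisfies $v(\Phi N)\geq v(N)-C$ for a constant $C$.

\begin{prop}\label{stable}
For outer $j$, the functors $*j$, $*G$, $E_j$ and $E$ preserve $\C$. On each $\C_{\bf a}$ they are bounded and have finite cohomological amplitude.
\end{prop}

\begin{proof}
For $N\in\J^\perp$ there are triangles
$$q^{-(j,N)}j\cdot N\to N\cdot j\to N*j,\qquad q^{-(\theta,N)}t^{-n}H\cdot N\to N\cdot G\to N*G .$$
In the second, the first map is adjoint to the inclusion of $N\otimes1$ in $E^*(N\cdot G)\cong q^{-(\theta,N)}t^{-n}N\otimes\Bbbk[x]$. Since $E^*(H\cdot N)\cong N\otimes\Bbbk[x]$, the functor $E^*$ inverts this map, and its cone lies in $\J^\perp$. The first triangle is obtained in the same way. These triangles give the second claim for $*j$ and $*G$. For $E_j$ and $E$ it holds because $j$ and $G$ are perfect.

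It remains to apply the functors to \eqref{gen}. The modules of the form $M^\pm$ are closed under restriction on the right and under taking the kernel and cokernel of $b$ for an outer letter. Together with \eqref{der}, the Mackey filtration and lemmas \ref{leib} and \ref{even}, this settles $*j$, $E_j$ and $E$.

For $*G$, move $G$ to the left past the $S_c$. By lemma \ref{even} the error terms lie in $\C$. If $n=0$, what remains lies in $\J$. Otherwise move $G$ past $M^-$ by lemma \ref{comm}(2). Let $G_c$ be the root module of weight $\theta$ all of whose words end in $c$, so that $G_0=H$ and $G_n=G$. Two applications of \eqref{glue} give
\begin{equation}\label{HG}
0\to qG_c\to X_{c,1}\cdot X_{c,-1}/(x-x')\to G_{c-1}\to0 .
\end{equation}
So, up to objects of $\C$, we may replace $G$ by $t^{-n}H$. By lemma \ref{comm}(2), $H$ commutes with $M^+$ up to shift, and the resulting product lies in $\J$.
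\end{proof}

\subsection{Equivalences of Categories}
The letter $s^\pm$ moves a particle from slot $\pm s$ to slot $\pm(s+1)$.

\begin{prop}\label{slide}
If slot $\pm s$ holds $a$ particles and slot $\pm(s+1)$ is empty, then $*(s^\pm)^{(a)}$ is an equivalence.
\end{prop}

\begin{proof}
Let $j=s^\pm$, let $F=*j^{(a)}$, and let $F^R$ be its right adjoint. Take a standard object $D$, and let $D'$ be obtained by moving the $a$ particles. Replace divided powers by ordinary powers for the moment. By \eqref{der} and the Mackey filtration, $D*j^a$ is filtered by $a!$ shifts of $D'$, and $E_j^aD'$ by $a!$ shifts of $D$. The filtrations split by proposition \ref{sod}. By Krull--Schmidt, $FD$ is a shift of $D'$ and $F^RD'$ is a shift of $D$.

Thus $F^RFD\cong q^kD$ and $FF^RD'\cong q^kD'$ with the same $k$. The unit and the counit are nonzero, so $k\le0$ and $k\geq0$. Hence both are isomorphisms on generators.
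\end{proof}

We call these equivalences \emph{slides}. Given a sorted boundary, place its upward strands in order in positive slots and its downward strands in negative slots. A strand with label $a$ consists of $a$ particles, and we allow $a=0$. Any two placements can be slid to a common one. Two slides that apply to the same placement involve nonadjacent letters, so they commute. The categories $\C_{\bf a}$ of all placements are therefore identified, uniquely up to isomorphism. We make this identification from now on.

\section{Diagram Relations}

\subsection{Diagram 1}
Let $w$ be an outer path, or an increasing path containing $0,\dots,n$. By \eqref{glue} and proposition \ref{stable}, the functor $*L(w)^{(a)}$ preserves $\C$ and is bounded. Such functors obey three rules.
\begin{enumerate}
\item[(M1)] Two of them commute if their letters are distinct and nonadjacent.
\item[(M2)] $*L(w)^{(a)}$ commutes with $*Y$ if $Y$ involves only interior letters of $w$.
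\item[(M3)] Cut $w$ at a slot that is empty in $N$ into an inner part $u$ and an outer part $v$. Then $N*L(w)^{(a)}$ is isomorphic to $N*L(u)^{(a)}*L(v)^{(a)}$ if $w=uv$, and to $t^a$ times this if $w=vu$.
\end{enumerate}
Rule (M2) is lemma \ref{comm}(1). In (M3), $N*L(v)=0$ because an occupation number is negative. So the two cases follow from lemma \ref{div} with $k=a$ and from its dual.

When we work on one side, we number consecutive slots $1,2,3,\dots$ outwards from any convenient place, and write $i$ for the letter between slots $i$ and $i+1$. Suppose that two neighboring strands lie in slots $1$ and $2$, the inner one has label $a$, and slot $3$ is free. Define
$$\sigma=*L(12)^{(a)},\qquad\bar\sigma=*\,t^{-a}L(21)^{(a)} .$$
On the negative side we write $\tau$ and $\bar\tau$. Define also
$$\cu=*G^{(a)},\qquad\ca=q^{-a(m-a)}t^{na}E^{(a)},$$
where $E^{(a)}$ is right adjoint to $*G^{(a)}$. Before $\cu$ is applied the slots $\pm1$ are free. Before $\ca$ is applied they both carry label $a$.

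The crossings are compatible with slides. For slides of other strands this is (M1). By (M3), applying $\sigma$ and then sliding both strands gives $*L(123)^{(a)}\cdot2^{(b)}$, where $b$ is the second label. The opposite order gives $*2^{(b)}\cdot L(123)^{(a)}$. These agree by (M2), and the same argument applies to $\bar\sigma$.

Any path functor can now be computed. Lengthen the path by (M3), use (M2) to slide apart the strands that it passes, and cut it by (M3). An outward path gives a product of crossings $\sigma$. An inward path of length $l$ gives $t^{a(l-1)}$ times a product of crossings $\bar\sigma$. For the increasing paths
$$Y_+=L(0,\dots,n+1),\qquad Y_-=L(-1,\dots,n),\qquad Z=L(-1,\dots,n+1),$$
each passing a strand in every slot interior to it, we obtain
\begin{equation}\label{YZ}
*Y_+^{(a)}\cong\sigma_1\cu,\qquad *Y_-^{(a)}\cong t^a\bar\tau_1\cu,\qquad *Z^{(a)}\cong t^a\sigma_1\bar\tau_1\cu .
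\end{equation}
If the slots $\pm1$ are free, then $*Z^{(a)}\cong t^a\cu$.

\begin{prop}
The functor $\bar\sigma$ is inverse to $\sigma$, and (D1) holds.
\end{prop}

\begin{proof}
By lemma \ref{comm}(2) and its mirror image, $L(21)$ commutes with $L(23)$, and $L(12)$ commutes with $L(32)$, with no shift. Hence
$$\bar\sigma\sigma=*\,t^{-b}L(12)^{(a)}\cdot L(32)^{(b)}\cong *\,t^{-b}L(32)^{(b)}\cdot L(12)^{(a)}.$$
On the right both paths pass empty slots, so this is a composite of slides by (M3). The product $\sigma\bar\sigma$ is treated in the same way. By (M2), a path that passes two strands commutes with their crossing. This is the braid relation. The rest of (D1) is (M1).
\end{proof}

\subsection{Diagrams 2, 3 and 4}
To handle caps we compare $E\Pi$ with $\Pi E$.

\begin{prop}\label{KK}
For $K\in\D$ of weight $\beta+\theta$ there is a natural triangle
$$q^{-(\theta,\beta)}t^{-n}\,\Pi E^*K\to\Pi EK\to E\Pi K,$$
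whose second map is induced by $K\to\Pi K$.
\end{prop}

\begin{proof}
Write $z=q^{-(\theta,\beta)}t^{-n}$. For $K'$ of weight $\beta$, lemma \ref{leib} gives natural isomorphisms
$$\Pi E(H\cdot K')\cong z\,\Bbbk[x]\otimes\Pi K',\qquad\Pi E^*(H\cdot K')\cong\Bbbk[x]\otimes\Pi K' .$$
Take $K'=E^*K$ in the first, restrict to $1\in\Bbbk[x]$, and compose with the counit $H\cdot E^*K\to K$. This gives a natural map $\nu_K\colon z\Pi E^*K\to\Pi EK$.

If $K=j\cdot K'$ with $j$ outer, both sides vanish. If $K=H\cdot K'$, the summand $x^i\otimes\Pi K'$ of $\Pi E^*K$ comes from the map adjoint to the endomorphism $x^i\cdot1$ of $H\cdot K'$. So $\nu_K$ maps it identically onto the summand $x^i\otimes\Pi K'$ of $\Pi EK$. Thus $\nu$ is an isomorphism on $\J$.

Now take the natural triangle $\Gamma K\to K\to\Pi K$ with $\Gamma K\in\J$, and apply $\Pi E$. Since $E^*\Pi K=0$, we have $\Pi E\Gamma K\cong z\Pi E^*\Gamma K\cong z\Pi E^*K$.
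\end{proof}

\begin{lemma}\label{pass}
Let $Y$ be a divided power of $Z$ or of an outer path. For $N\in\C$ there is a natural isomorphism $E^{(a)}(N*Y)\cong q^{-a(\theta,Y)}(E^{(a)}N)*Y$.
\end{lemma}

\begin{proof}
Put $K=N\cdot Y$. By lemma \ref{leib}, $EY=E^*Y=0$ and $E^*K=0$. Then $E^*E^iK=0$ for all $i$, and proposition \ref{KK} shows that $\Pi E^aK\to E^a\Pi K$ is an isomorphism. By lemma \ref{leib}, so is the map $E^aK\to q^{-a(\theta,Y)}E^aN\cdot Y$ that projects to the Mackey term in which the last letters all come from $N$. Both maps are natural in the module $G^a$, so they restrict to its summand $G^{(a)}$.
\end{proof}

\begin{prop}
The functors $\cu$ and $\ca$ are compatible with slides, and (D2), (D3) and (D4) hold.
\end{prop}

\begin{proof}
Slides and crossings of the other strands involve only the letters $s^\pm$ with $s\geq2$. They commute with $\cu$ by (M1) and with $\ca$ by lemma \ref{pass}. This gives the first claim and (D2).

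By (M2), $G^{(a)}$ commutes with $Z^{(b)}$. By \eqref{YZ} this says $\sigma_1\tau_1^{-1}\cu\cu\cong\cu\cu$, which is the first half of (D3). The second half follows by taking right adjoints. Finally $(\theta,Z)=0$, so (D4) is lemma \ref{pass} for $Y=Z^{(b)}$.
\end{proof}

\subsection{Diagram 5}

\begin{lemma}\label{cancel}
Let $\Phi$ be an exact endofunctor of $\C_{\bf a}$ preserving sums. If $[a]^!\Id\cong[a]^!\Phi$ compatibly with shifts, then $\Id\cong\Phi$.
\end{lemma}

\begin{proof}
For standard $D$ we have $\Phi D\cong D$ by Krull--Schmidt. Since $\End D$ is nonnegatively graded, the matrix of the given isomorphism at $D$ is block triangular. The top power of $q$ in $[a]^!$ has coefficient $1$. The corresponding diagonal entry is a natural map $\Id\to\Phi$ that is invertible on every $D$, and hence everywhere.
\end{proof}

\begin{prop}\label{curl}
Put $\varphi_a=q^{a(m-a)}t^{a(1-n)}$. On a strand with label $a$ we have $\ca\sigma_1\cu\cong\varphi_a$ and $\ca\tau_1^{-1}\cu\cong\varphi_a^{-1}$.
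\end{prop}

\begin{proof}
We have $EY_-=1^-$, $E^*Y_-=0$, $EY_+=0$ and $E^*Y_+=t^{-n}1^+$. Apply lemma \ref{leib} to $Y_\pm^a$. The resulting filtrations have projective subquotients in a single cohomological degree, so they split. Thus
$$E^aY_-^{(a)}\cong[a]^!(1^-)^{(a)},\qquad E^{*a}Y_+^{(a)}\cong[a]^!\,t^{-na}(1^+)^{(a)} .$$

Let $N$ have label $a$ in slot $-1$, with slots $1$ and $-2$ free. Then $EN=0$, and $E^*(N\cdot Y_-^{(a)})=0$. As in lemma \ref{pass},
$$E^a(N*Y_-^{(a)})\cong N*E^aY_-^{(a)}\cong[a]^!\,N*(1^-)^{(a)} .$$
The right side is $[a]^!$ times a slide. By lemma \ref{cancel} and \eqref{YZ}, $E^{(a)}\tau_1^{-1}\cu\cong t^{-a}$.

Now let $N$ have label $a$ in slot $1$, with slots $-1$ and $2$ free. Put $K=N\cdot Y_+^{(a)}$ and $h=(\theta,N)=a-m$. Then $EK=0$, so $EE^{*i}K=0$ for all $i$. We apply proposition \ref{KK} $a$ times. The values of $(\theta,\beta)$ are $h+a-2i$ for $1\le i\le a$, and their sum is $a(h-1)$. So
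$$E^a\Pi K\cong q^{-a(h-1)}t^{-na}\,\Pi E^{*a}K[a]\cong[a]^!\,q^{-2ah}t^{a-2na}\,N*(1^+)^{(a)} .$$
By lemma \ref{cancel}, $E^{(a)}\sigma_1\cu\cong q^{2a(m-a)}t^{a-2na}$. The shift in the definition of $\ca$ gives both formulas.
\end{proof}

Divide $\sigma_i$ and $\tau_i$ by $\varphi_a$ whenever both strands have label $a$. This preserves (D1)--(D4) and gives (D5). We call the results the \emph{normalized} crossings.

\subsection{Rungs}
For neighboring strands with labels $(a,b)$ in slots $1$ and $2$, the \emph{rung} $f=*1$ changes the labels to $(a-1,b+1)$. In the next lemma the crossings are not normalized.

\begin{lemma}\label{rung}
Rungs are compatible with slides and can be moved over and under a third strand. Moreover $\sigma^2f\cong q^{2(b-a+1)}f\sigma^2$.
\end{lemma}

\begin{proof}
We use lemma \ref{div} with $k=1$, and its mirror image. In each use the cone acts by zero, because it is built from functors that pass through a negative occupation number.

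Compatibility with slides compares $1\cdot2^{(b+1)}\cdot1^{(a-1)}$ with $2^{(b)}\cdot1^{(a)}\cdot2$. Both act as $2^{(b)}\cdot L(12)\cdot1^{(a-1)}$. The second claim is (M2). For the third, put $A=L(12)$, $B=L(23)$ and $Q=A^{(a-1)}\cdot L(123)\cdot B^{(b)}$. With lemma \ref{comm}(1) and its mirror image we obtain
\begin{align*}
f\sigma^2&=*A^{(a)}\cdot B^{(b)}\cdot3\cong *\,q^{-b}A^{(a)}\cdot3\cdot B^{(b)}\cong *\,q^{a-1-b}Q,\\
\sigma^2f&=*1\cdot A^{(a-1)}\cdot B^{(b+1)}\cong *\,q^{1-a}A^{(a-1)}\cdot1\cdot B^{(b+1)}\cong *\,q^{1-a+b}Q.\qedhere
\end{align*}
\end{proof}

\section{Crossings}

\subsection{The Tangle Relations}
For a boundary $\varepsilon$ labeled by integers, let $\C(\varepsilon)$ be the category $\C^f_{\bf a}$ of the sorted boundary. Assign functors to elementary tangles as in section \ref{graph}. In this subsection all crossings are normalized, and equalities are isomorphisms of functors.

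\begin{theorem}\label{main}
This assignment defines an isotopy invariant $\F_0$ of unframed oriented tangles labeled by positive integers, compatible with composition.
\end{theorem}

\begin{proof}
By [Ka, XII.2.2] we must check that distant generators commute, and that eight relations hold. We number these as in [Su]. Labels are carried along by every relation, so we suppress them. We use only (D1)--(D5).

First,
\begin{align*}
\ca\sigma_1^{-1}\cu&=\ca\sigma_1^{-1}(\cu\ca)\sigma_1\cu=\ca\ca\sigma_2^{-1}\sigma_1\sigma_2\tau_1^{-1}\cu\cu=\ca\ca\tau_1^{-1}\sigma_1\sigma_2\sigma_1^{-1}\cu\cu\\
&=\ca\ca\sigma_2\tau_1^{-1}\cu\cu=\ca\sigma_1(\ca\tau_1^{-1}\cu)\cu=1 .
\end{align*}
The relations are symmetric under $\sigma_i\leftrightarrow\tau_i^{-1}$, so $\ca\tau_1\cu=1$ as well. Next, (D4), the identity $\tau_2\tau_1^{-1}\tau_2^{-1}=\tau_1^{-1}\tau_2^{-1}\tau_1$ and (D3) give
\begin{equation}\label{prod}
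(\ca\sigma_1^k\tau_1\cu)(\ca\sigma_1^l\tau_1^{-1}\cu)=\ca\ca\,(\sigma_1^{-1}\sigma_2^k\sigma_1\sigma_2^l\sigma_1)\,\tau_2^{-1}\cu\cu .
\end{equation}
For $(k,l)=(-1,0)$ the braid in parentheses is $\sigma_2^2\sigma_1^{-1}\sigma_2^{-1}$. Hence
$$\ca\sigma_1^{-1}\tau_1\cu=\ca\sigma_1^2(\ca\sigma_1^{-1}\cu)\sigma_1^{-1}\tau_1^{-1}\cu=\cu\ca .$$
So (D1)--(D5) remain true when all crossings are inverted.

We may assume that no strands lie to the left of the relation being checked. Indeed, let $p$ be the number of upward strands. Conjugation by $\sigma_1\cdots\sigma_{p-1}$ takes the operators $\sigma_i,\cu,\ca$ that avoid the outermost strand to $\sigma_{i+1},\cu_{1,0},\ca_{1,0}$. There is a similar conjugation for downward strands. So $\sigma_{r+i},\tau_{s+i},\cu_{r,s},\ca_{r,s}$ again satisfy (D1)--(D5).

\emph{Distant generators.} If one of them is a crossing, they commute by (D1) and (D2). Otherwise (D2) reduces the claim to (D3) or to $\ca\sigma_1^{\pm1}\tau_1^{\mp1}\cu=\cu\ca$.

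\emph{Relations 1 and 2.} The four zigzags are $\ca\sigma_1^{\pm1}\cu=1$ and $\ca\tau_1^{\pm1}\cu=1$.

\emph{Relation 3.} Put $\omega=\tau_2\tau_3\tau_1\tau_2$, so that $\omega\tau_1=\tau_3\omega$. Then
$$\ca\ca\omega\cu\cu=\ca\tau_1\tau_2\tau_1\cu=\ca\tau_2\tau_1\tau_2\cu=\tau_1^2,$$
and likewise $\ca\ca\omega^{-1}\cu\cu=\tau_1^{-2}$. For $e=\pm1$, the two rotations of an upward crossing are
\begin{align*}
\ca_{0,2}\ca_{1,2}\,\sigma_1^e\,\cu_{0,1}\cu&=\ca\ca\,\omega\tau_1^{e-2}\,\cu\cu=\tau_1^e,\\
\ca\ca_{0,1}\,\sigma_1^e\,\cu_{1,2}\cu_{0,2}&=\ca\ca\,\tau_1^{e+2}\omega^{-1}\,\cu\cu=\tau_1^e .
\end{align*}

\emph{Relations 4, 5 and 6.} The first two are (D1). The curl is $\ca_{1,0}\sigma_1^e\cu_{1,0}=\ca\sigma_1^e\cu=1$.

\emph{Relations 7 and 8.} These say that the sideways crossings
$$\ca_{1,1}\sigma_1^e\cu=\ca\sigma_1^{e-1}\tau_1\cu\qquad\text{and}\qquad\ca\sigma_1^{-e}\cu_{1,1}=\ca\sigma_1^{1-e}\tau_1^{-1}\cu$$
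are mutually inverse. For $e=1$ both are the identity. For $e=-1$, use \eqref{prod} with $(k,l)=(-2,2)$. The braid in parentheses is $\sigma_2^2\sigma_1\sigma_2^{-2}$, so the product is $\ca\sigma_1^2(\ca\sigma_1\cu)\sigma_1^{-2}\tau_1^{-1}\cu=1$. Inverting all crossings gives the product in the other order.
\end{proof}

For a framed tangle drawn with the blackboard framing, define $\F(T)$ by shifting $\F_0(T)$. Each crossing of sign $e$ with labels $a,b$ contributes the cohomological shift $[eab]$, and also $\varphi_a^e$ if $a=b$. The total shift is invariant under framed isotopy and additive under composition. With proposition \ref{stable}, this proves Theorem A when all labels are columns.

\subsection{The Grothendieck Group}
From here on $\sigma_i$ and $\tau_i$ are not normalized.

\begin{theorem}\label{decat}
Theorem B holds when all labels are columns.
\end{theorem}

\begin{proof}
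The shifts $[eab]$ only change the sign of the braiding of $V$. By section \ref{graph}, it is therefore enough to identify $\sigma_i,\tau_i,\cu,\ca$ with the Reshetikhin--Turaev operators for the braiding $-R$ and the twist $[\varphi_1]=(-1)^{n-1}q^{m-n}$. The twist of $\Lambda^aV$ is then $[\varphi_1]^aq^{-a(a-1)}=[\varphi_a]$.

\emph{A basis.} Consider the products \eqref{gen} in which $M^+\cdot M^-$ is a monomial in the $X_{c,s}$, ordered by decreasing $s$ and then by increasing $c$. The ordered monomials in the root vectors from an interval of a convex order form a basis of a subalgebra, and so do the reversed monomials [LS]. Hence our products form a basis, and
$$[\C^f_{\bf a}]=\bigotimes_sW^{\pm}_{a_s},$$
where the sign is that of $s$. A basis of $W_a^\pm$ is indexed by the multisets of $a$ indices with no even index repeated. So $\dim W_a^\pm=\dim\Lambda^aV$.

Call an operator \emph{local} if it is the identity on the factors of the slots that it does not involve. By \eqref{der} and \eqref{wts}, each $*j$ is local, and slides preserve basis vectors. The proof of proposition \ref{stable} shows that $*G$ is local too. Thus crossings, rungs and cups are local.

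For $0<s<s'$ and $c\le c'$ the characters satisfy
$$X_{c,s}X_{c',s'}=q^{-\delta_{cc'}}X_{c',s'}X_{c,s}.$$
For $c'=n$ this is lemma \ref{comm}(2), and the other cases follow by applying $\ad_{n-1},\dots,\ad_{c'}$. The negative side is symmetric, with the order of the indices reversed. So on either side a basis monomial can be reordered by increasing index without change. By \eqref{der}, the outer letters of one side then act as the lowering generators of $U_q(\mathfrak{sl}_\infty)$ on a tensor product of $n$ quantum symmetric algebras and $m$ quantum exterior algebras.

\emph{Label $1$.} By \eqref{glue}, $[\sigma]=[*1\cdot2]-q[*2\cdot1]$, and $*2\cdot1$ is a composite of slides. Let the inner and outer particles have indices $c$ and $d$. By \eqref{der} and \eqref{wts}, $[*1\cdot2]$ sends $v_c\otimes v_d$ to
$$\begin{cases}
0&c=d\text{ even},\\
(q+q^{-1})\,v_c\otimes v_c&c=d\text{ odd},\\
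v_d\otimes v_c+q^{-1}v_c\otimes v_d&c<d,\\
v_d\otimes v_c+q\,v_c\otimes v_d&c>d.
\end{cases}$$
So $W_1^+=V$ and $[\sigma]=-R$.

Now let the particles in slots $1$ and $-1$ have indices $c$ and $d$. Lemma \ref{leib}(1) separates off the $S$ factors and the hooks in all other slots. So $[\ca]$ is local. It vanishes unless $c=d$. For even $c=d$ it is nonzero by lemma \ref{even}. For odd $c=d$ it is nonzero because $E(X_{c,1}\cdot X_{c,-1})\cong t^{c-n-1}\Bbbk[x]$, by the second adjunction between induction and restriction. After rescaling its basis, we may identify $W_1^-$ with $V^*$ so that $[\ca]$ is the evaluation map. Then (D3) forces the local operator $[\tau]$ to be the braiding of $V^*$.

\emph{Label $a$.} Use rungs and strands with label $0$ to split a strand into labels $(1,a-1)$, and continue with the outer strand. This gives a local map $\iota\colon W_a^\pm\to(W_1^\pm)^{\otimes a}$. A nonzero vector of $W_a^\pm$, followed by empty slots, is a highest weight vector that generates an $a$th symmetric power. The map $\iota$ sends it to a nonzero vector of weight $(1,\dots,1)$, on which each crossing acts by $q^{-1}$. Counting dimensions, $\iota$ identifies $W_a^\pm$ with $\Lambda^aV$ or $\Lambda^aV^*$.

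By lemma \ref{rung}, $\iota$ takes crossings to cabled crossings. By lemma \ref{pass}, splitting both central strands into $(1,a-1)$ and capping the inner pair gives $E$, up to slides and a shift. Hence $[\ca]$ is a nonzero multiple of the cabled cap. We absorb this scalar in the identification of $W_a^-$.

Finally, $[\cu]$ is local and satisfies $[\ca\sigma_1\cu]=[\varphi_a]$. This equation has only one local solution, because the cap is nondegenerate and the partial transpose of the braiding is invertible. The Reshetikhin--Turaev cup is a solution.
\end{proof}

\begin{remark}
By proposition \ref{sod}, $\C(\emptyset)$ is the category of finite bigraded vector spaces. By proposition \ref{KK}, for $n>0$ the unknot with label $V$ has homology $\Bbbk[x]\oplus q^{2m-2n}\Bbbk[x][1-2n]$, up to shift. For $m=n=1$, let $D$ be the standard object with one even particle. If $T$ is a $(1,1)$-tangle with all labels $V$, then the Euler characteristic of $\RHom(D,\F_0(T)D)$ is the Alexander polynomial of the closure of $T$, up to sign.
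\end{remark}

\section{Arbitrary Partitions}

\subsection{Projectors}
A \emph{block} is a set of consecutive strands with the same orientation. For a block with labels ${\bf a}=(a_1,\dots,a_k)$, let $\Omega_{\bf a}$ be $t^{2d({\bf a})}$ times the inverse of the full twist, written in the $\sigma_i$ or the $\tau_i$.

Let $\Psi$ be a composite of rungs and crossings in the block that changes the labels from $\bf b$ to $\bf a$. The full twist is the product of $\sigma_i^2$ and a braid in which strands $i$ and $i+1$ stay parallel. So lemma \ref{rung} gives, up to a cohomological shift,
\begin{equation}\label{twist}
\Omega_{\bf a}\Psi\cong q^{\kappa({\bf b})-\kappa({\bf a})}\Psi\Omega_{\bf b}.
\end{equation}
Call $\Psi$ \emph{higher} if $\kappa({\bf b})>\kappa({\bf a})$.

\begin{lemma}\label{grow}
For finite $N$ there is a map $N\to\Omega_{\bf a}N$ whose cone $N_1$ lies in the thick subcategory generated by the images of higher functors. There is a constant $C$, independent of $N$ and $l\geq0$, with
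$$v(\Omega_{\bf a}^lN)\geq v(N)-C,\qquad v(\Omega_{\bf a}^lN_1)\geq v(N)+l-C .$$
\end{lemma}

\begin{proof}
First take two strands with labels $(a,b)$, and put $d=\min(a,b)$ and $P_i=2^{(i)}\cdot1^{(a)}\cdot2^{(a-i)}$. By (K2), $\sigma$ is given by a complex with terms $t^iP_i$, and $\bar\sigma$ by the dual complex, with terms $t^{-i}P_i$. The terms with $i>d$ act by zero. For $i<d$, the functor $*P_i$ passes through the labels $(a+b-i,i)$ and ends with a summand of a power of a rung. Truncating the complexes gives maps
$$\sigma N\to t^dN*P_d\to t^{2d}\bar\sigma N,$$
whose cones are built from the $N*P_i$ with $i<d$.

Apply this to each crossing of the half twist, and compose with the inverse half twist. We obtain a map $N\to\Omega_{\bf a}N$. Its cone is a finite extension of shifted summands of objects $\Psi\Psi'N$, where $\Psi$ is higher and $\Psi'$ is bounded. These functors and shifts do not depend on $N$.

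We prove the estimates by descending induction on $\kappa$, among the finitely many sequences with the same length and sum. The first estimate for higher $\bf b$, together with \eqref{twist}, gives the second estimate for $\bf a$. This gives the first for $\bf a$, because $\Omega_{\bf a}^lN$ is built from $N$ and the $\Omega_{\bf a}^iN_1$ with $i<l$.
\end{proof}

Write $\Omega=\Omega_{\bf a}$. Call a finite object $N$ \emph{fixed} if $\Omega N\cong N$, and \emph{null} if $v(\Omega^lN)\to\infty$.

\begin{prop}\label{proj}
The null objects and the fixed objects form a semiorthogonal decomposition of the category of finite objects. The projection $P$ onto the fixed objects is bounded. If $\lambda$ has columns $\bf a$, then $[P]$ is the projector onto $V_\lambda$ or $V_\lambda^*$.
\end{prop}

\begin{proof}
Let $PN$ be the homotopy colimit of $N\to\Omega N\to\Omega^2N\to\cdots$, where each map is $\Omega$ applied to the previous one. By lemma \ref{grow}, the cohomology stabilizes in each $q$-degree. So $PN$ is finite, $v(PN)\geq v(N)-C$, and $[PN]=\lim_l[\Omega]^l[N]$. The equivalence $\Omega$ preserves homotopy colimits. Hence $PN$ is fixed, and the fiber of $N\to PN$ is null.

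Let $K$ be fixed and let $\Psi$ be higher. Its right adjoint $\Psi^R$ is bounded. By \eqref{twist} and lemma \ref{grow}, $v(\Psi^RK)=v(\Psi^R\Omega^lK)\to\infty$, so $\Psi^RK=0$. Thus $K$ is right orthogonal to all $\Omega^lN_1$, and $\RHom(PN,K)\cong\RHom(N,K)$. If $N$ is null then $PN=0$, which proves semiorthogonality. The last claim follows from theorem \ref{decat} and \eqref{eigen}.
\end{proof}

\subsection{Proof of Theorems A and B}
Given a framed tangle labeled by partitions, replace each component by its parallel cable, with one strand for each column. Every boundary point becomes a block.

\begin{lemma}\label{move}
The projectors of different blocks commute. Moving a projector along its component does not change the functor of a cabled tangle, up to isomorphism.
\end{lemma}

\begin{proof}
A bounded functor that intertwines the functors $\Omega$ of two blocks preserves null objects and fixed objects. So it intertwines their projectors. Up to a shift depending only on $\lambda$, the functor $\Omega$ is that of a full twist, and a full twist can be moved along a cable. By theorem \ref{main}, a projector therefore passes through any cabled tangle in which its block runs from bottom to top. In particular it commutes with the $\Omega$ of another block, and hence with the projector of that block.

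It remains to treat a cabled cup $\cu$ and a cabled cap $\ca$. Use subscripts $\pm$ for their two ends, and let $\Gamma_+$ be the fiber of $\Id\to P_+$. We have $\Omega_+\cu\cong\Omega_-\cu$ and $\ca\Omega_+\cong\ca\Omega_-$.

Since $\Omega_-^l\Gamma_+\cu N\cong\Omega_+^l\Gamma_+\cu N$, the object $\Gamma_+\cu N$ is null for $\Omega_-$. So $P_-\cu\cong P_-P_+\cu$, and by symmetry this is $P_+\cu$. Next,
$$\ca\Gamma_+P_-N\cong\ca\Omega_-^l\Gamma_+P_-N\cong\ca\Omega_+^l\Gamma_+P_-N$$
for all $l$, and $v$ of the right side tends to infinity. So this object is zero, and $\ca P_-\cong\ca P_+P_-\cong\ca P_+$.
\end{proof}

Let $\C(\varepsilon)$ consist of the finite objects for the cabled boundary that are fixed for every block. Let $\F(T)$ be the functor of the cable of $T$, with a projector inserted on each component. For a single column $\Omega=P=\Id$, so this extends the earlier definition.

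By lemma \ref{move} and $P^2\cong P$, the functor does not depend on the position of the projectors, nor on their number as long as each component has one. Hence it maps $\C(\varepsilon)$ to $\C(\varepsilon')$ and is compatible with composition. Before any elementary move of a framed diagram, we can slide the projectors above or below the place where it occurs. The move then gives an isomorphism by theorem \ref{main}. This proves Theorem A.

By theorem \ref{decat} and proposition \ref{proj}, $[\F(T)]$ is the Reshetikhin--Turaev operator of the cable, with the projector onto $V_\lambda$ inserted on each component with label $\lambda$. This is the Reshetikhin--Turaev operator of $T$, which proves Theorem B. \qed

\end{document}
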